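\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\1}{{\bf 1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ot}{\otimes}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Unitary holomorphic VOAs]{Pencils of curves and unitary holomorphic vertex operator algebras of central charge 24}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

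\begin{abstract}
In 1988, Frenkel, Lepowsky and Meurman conjectured that the moonshine vertex operator algebra is the only holomorphic vertex operator algebra of central charge $24$ with trivial weight one subspace. We prove this conjecture for unitary vertex operator algebras. Pencils of curves of genus at most $11$ show that all tensor identities of bounded width in the Griess algebra of the Monster also hold in the Griess algebra of any other candidate. From these identities we construct Ising vectors as joint eigenvalues of commuting operators. It follows that there are exactly $71$ unitary strongly rational holomorphic vertex operator algebras of central charge $24$, one for each Lie algebra in Schellekens' list.
\end{abstract}
\maketitle

\section*{Introduction}
An even unimodular lattice of rank $24$ is determined by its roots, and the one without roots is the Leech lattice. The same pattern is expected for holomorphic vertex operator algebras (VOAs) $V$ of central charge $24$, with the Lie algebra $V_1$ in place of the roots. Schellekens \cite{Sc} listed $71$ possibilities for $V_1$. For $V_1=0$, the expectation is the conjecture of Frenkel, Lepowsky and Meurman \cite{FLM} that $V$ is the moonshine VOA $V^\natural$.

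Lam and Shimakura \cite{LS1} determined the Lie algebras $V_1$ that occur when $V$ is framed, that is, when its conformal element is a sum of $48$ mutually orthogonal Ising vectors. They later showed that there are exactly $56$ such VOAs \cite{LS2}. For $V_1\ne0$, the assumption of a frame has since been removed by the work of many authors: there are exactly $70$ VOAs, each determined by $V_1$ (see \cite{EMS,LS3,MS}). All of them are unitary \cite{CGGH,La}.

The case $V_1=0$ has remained open. The isomorphism $V\cong V^\natural$ is known under each of the following assumptions:
\begin{enumerate}
\item $V_2$ is isomorphic to the Griess algebra of the Monster \cite{DGL};
\item $V$ is framed \cite{LY};
\item $V$ contains two orthogonal Ising vectors \cite{ALY}.
\end{enumerate}
Each of them supplies Ising vectors from the start. In another direction, Carpi and Codogni \cite{CC} showed that $V$ and $V^\natural$ have the same partition functions if the slope of $\overline{\mathcal M}_g$ exceeds $6$ for every $g$ (see also \cite{GV}). They reduced uniqueness to this open slope conjecture and two conjectures on the Monster orbifold.

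In this article we construct Ising vectors from unitarity alone. Our main result is the following.

\begin{theorem}\label{main}
Let $V$ be a unitary strongly rational holomorphic VOA of central charge $24$ with $V_1=0$. Then $V\cong V^\natural$.
\end{theorem}

Together with the results quoted for $V_1\ne0$, this extends the classification in \cite{LS1,LS2} from framed VOAs to all unitary ones.

\begin{corollary}\label{71}
Up to isomorphism, there are exactly $71$ unitary strongly rational holomorphic VOAs of central charge $24$. Each is determined by its weight one Lie algebra.
\end{corollary}

We do not prove the conjecture for VOAs that are not assumed to be unitary; see Remark \ref{rem}.

The proof starts from the observation in \cite{CC} that $V_1=0$ forces a difference of partition functions to vanish to order two at nodal curves. We apply it to curves with marked points, where known pencils of genus at most $11$ are enough. This lets us carry the moments of degree at most $10$ of the $2A$-axes from $V^\natural$ over to $V$. To show that these moments can be carried over, we rederive with degree bounds the relations between two axes due to Sakuma \cite{Sa} and Hall, Rehren and Shpectorov \cite{HRS}. The last step, recovering points from moments through commuting operators, is modelled on the theory of flat moment matrices \cite{CF}.

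The article is organized as follows. In Section 1, we recall facts on Griess algebras and define elementary operators on tensors. In Section 2, we compare the correlation functions of $V$ and $V^\natural$. Section 3 treats the relations between two axes, and Section 4 the moments of the axes of $V^\natural$. In Section 5, we construct Ising vectors in $V$ and prove Theorem \ref{main}.

\section{Preliminary}

\begin{center}
{\bf Notations}\\[1mm]
\begin{small}
\begin{tabular}{ll}
$B$, $\{u_i\}$ & The real Griess algebra and an orthonormal basis of it.\\
$\cP_n$ & $\bigoplus_{k\le n}\Sym^kB$, the polynomials of degree at most $n$ on $B$.\\
$E_n(x)$ & $\sum_{k\le n}x^{\ot k}$, so that $p(x)=(p|E_n(x))$ for $p\in\cP_n$.\\
$x_i$ & The linear polynomial $(u_i|x)$.\\
$\lambda$, $\nu$ & $(x|y)$ and $(xy|xy)$, which are given degrees $1$ and $2$.\\
$\cA$, $N$ & The set of $2A$-axes of $V^\natural$ and its size.\\
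$\cC_w$ & The algebra generated by elementary operators in weight at most $w$.\\
$Z_k$ & The subspace of $\Sym^kB$ defined in Section 1.1.\\
$O_{ij}$ & The operator $O$ applied to the $i$-th and $j$-th tensor factors.
\end{tabular}
\end{small}
\end{center}

We identify an operator $O$ on $\cP_n$ with its kernel $O(x,y)=(E_n(x)|OE_n(y))$, and also with a tensor in $\cP_n\ot\cP_n$.

\subsection{Vertex operator algebras and Griess algebras}
A VOA is \emph{strongly rational} if it is simple, rational, $C_2$-cofinite, self-dual and of CFT type. From now on, $V$ satisfies the assumptions of Theorem \ref{main}. So does $V^\natural$. The character of $V$ is $j-744$, so $\dim V_2=196884$ and $\dim V_4=864299970$.

By unitarity \cite{DL}, $V$ has a real form $\bigoplus_hU_h$ on which the invariant bilinear form is positive definite. Set $B=U_2$, with the commutative product and invariant inner product
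\[
ab=a_{(1)}b,\qquad (a|b)\1=16\,a_{(3)}b .
\]
If $x^2=x$ and $(x|x)=1$, then $2x$ is a Virasoro vector of central charge $1/2$. It generates a unitary, hence simple, Virasoro VOA, so it is an \emph{Ising vector}. Two such Ising vectors $2x,2y$ are orthogonal if $xy=0$.

\begin{theorem}[{\cite[Appendix A]{ALY}}]\label{ALY}
If $V$ contains two orthogonal Ising vectors, then $V\cong V^\natural$.
\end{theorem}

Put $[a,b]=a_{(0)}b-b_{(0)}a$, and define maps on $B\ot B$ by
\begin{gather*}
m(a\ot b)=ab,\qquad \pi(a\ot b)=a_{(-1)}b,\qquad s(a\ot b)=b\ot a,\\
(a\ot b\,|\,H(c\ot d))=(ac|bd).
\end{gather*}
The commutator formula gives
\begin{align*}
a_{(2)}c_{(0)}d&=a(cd)-c(ad)+(ac)d,\\
a_{(3)}c_{(-1)}d&=a(cd)-c(ad)+2(ac)d+\tfrac1{16}\big((a|c)d+(a|d)c\big).
\end{align*}
Hence, after rescaling the forms on $U_3$ and $U_4$ by fixed positive constants,
\begin{gather}
([a,b]\,|\,[c,d])=(ac|bd)-(ad|bc),\label{br}\\
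\pi^*\pi=1+s+16(m^*m+2H-sH).\label{pi}
\end{gather}

Let $Z_0=\R$, $Z_1=\omega^\perp$, and $Z_k=\Sym^kB\cap\ker\pi_{12}$ for $k\ge2$. Applying $L(1)$ and $L(2)$ to $\pi\psi=0$ shows that $Z_2$ is killed by $a\ot b\mapsto a_{(j)}b$ for all $j\ge-1$, and by contraction with $\omega$. Thus $Z_k\subset Z_1\ot Z_{k-1}$. By \eqref{pi}, $H=-1/8$ on $Z_2$.

\subsection{Axes of the moonshine VOA}
In this subsection $V=V^\natural$. Put $\alpha=1/4$, $\beta=1/32$ and $\gamma=\alpha-\beta$. For any $x\in B$, define
\begin{equation}\label{tau}
\tau_xa=a+\tfrac{2048}{7}\big(x(xa)-\tfrac14xa-\tfrac34(x|a)x\big).
\end{equation}
We also set
\[
\xi=256\lambda,\qquad \eta=256\big(1+\tfrac{2048}7(\nu-\tfrac14\lambda-\tfrac34\lambda^2)\big),
\]
so that $\eta=256(x|\tau_yx)$ when $x^2=x$ and $(x|x)=1$. We use the following facts from \cite{Co,No}; see also \cite{Mi} for (A1) and \cite{Ma} for (A4).

\begin{enumerate}
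\item[(A1)] The set $\cA$ is one orbit of the Monster, of size $N<9.8\cdot10^{19}$. Each $e\in\cA$ is an idempotent of norm $1$. Multiplication by $e$ has eigenspaces $B_1=\R e$, $B_0$, $B_\alpha$, $B_\beta$, with $B_0B_0\subset B_0$, $B_0B_\alpha\subset B_\alpha$ and $B_\alpha B_\alpha\subset B_1+B_0$. The map $\tau_e$, which is $-1$ on $B_\beta$ and $1$ on $B_\beta^\perp$, is an automorphism.
\item[(A2)] Pairs of axes fall into the nine types of Table \ref{nine}. Type $1A$ means $x=y$, and type $2B$ means $xy=0$. Each axis forms a pair of type $2B$ with $11707448673375$ others.
\item[(A3)] Every Monster-invariant polynomial of degree at most $5$ on $B$ is a linear combination of expressions in the product, the form and $\omega$.
\item[(A4)] Let $R_a$ be multiplication by $a$. Then $\Tr\,R_{a_1}\cdots R_{a_5}$ is a linear combination of such expressions and an alternating form. The terms $(a_1a_4|a_3(a_2a_5))$ and $(a_1a_5|a_3(a_2a_4))$ have nonzero coefficients in the ratio $4:-22$.
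\end{enumerate}

\begin{table}[ht]
\caption{Pairs of axes}\label{nine}
$\begin{array}{|c|ccccccccc|}\hline
&1A&2A&2B&3A&3C&4A&4B&5A&6A\\\hline
\xi&256&32&0&13&4&8&4&6&5\\
\eta&256&256&256&13&4&0&32&6&13\\\hline
\end{array}$
\end{table}

Consider the following polynomial of degree $4$ in $\lambda,\nu$:
\[
K=\frac{(\xi-4)\big((\xi-6)(\xi-13)(13\xi+256)-(\eta-\xi)(43\xi+106)\big)}{54867456000}.
\]
It equals $1$ on type $1A$, $1/1913625$ on type $2B$, and $0$ on the other types. Hence, for $e,f\in\cA$,
\begin{equation}\label{K}
K(e,f)(e|f)=\delta_{ef},\qquad K(e,f)\,ef=\delta_{ef}\,e,\qquad K(e,f)[e,f]=0,
\end{equation}
and (A2) gives
\begin{equation}\label{K2}
N<\sum_{e,f\in\cA}K(e,f)^2<4.2N .
\end{equation}
For any $V$, the polynomial $K$ is the kernel of a symmetric operator on $\cP_4$. Since $H=-1/8$ on $Z_2$, it acts on $Z_4$ as the scalar $b=56\cdot2^{32}/54867456000>0$.

\subsection{Elementary operators}
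Let $\cT_w$ be the direct sum of all tensor products of copies of $U_2,U_3,U_4$ of total weight at most $w$, including the empty product $\R$.

\begin{definition}
The \emph{elementary operators} are the projections onto summands, the permutations of factors, and the following maps and their adjoints, applied to factors of weight two:
\[
a\mapsto(a|\omega),\qquad a\ot b\mapsto (a|b),\quad ab,\quad a_{(0)}b,\quad a_{(-1)}b .
\]
Let $\cC_w$ be the algebra that they generate on $\cT_w$. Thus every intermediate tensor has weight at most $w$. A \emph{word} in $\cC_w$ is a formal linear combination of such compositions. A word can be evaluated in both $V$ and $V^\natural$.
\end{definition}

The algebra $\cC_w$ is closed under adjoints and contains the spectral projections of its symmetric elements. Since $2-s$ is invertible, \eqref{pi} shows that $H$ is given by a word in $\cC_4$. Hence a polynomial of degree $d$ in $\lambda,\nu$ is the kernel of an element of $\cC_{2d}$.

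A trivalent tree defines a multilinear form on $B$, with $(ab|c)$ at each vertex. Dividing its leaves into inputs and outputs gives an operator. A \emph{cherry} is a pair of leaves at one vertex. A \emph{caterpillar} is a tree whose inner vertices form a path. Every tree with at most five leaves is a caterpillar.

\begin{lemma}\label{tree}
\begin{enumerate}
\item A disjoint union of caterpillars with at most $n$ inputs and at most $n$ outputs belongs to $\cC_{2n}$.
\item For $V=V^\natural$, the operator $((a_1b_1)(a_2b_2)|a_3b_3)$ with inputs $a_i$ and outputs $b_i$, symmetrized in $a_1,a_2$, belongs to $\cC_6$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Apply first the components that do not increase the number of factors. This reduces us to one tree, which we may assume has at least four leaves. If a cherry consists of two inputs, apply $m$ first. If it consists of two outputs, apply $m^*$ last. Otherwise, take a cherry and a leaf at the adjacent vertex. These two vertices form a copy of $H$, which we apply first if that leaf is an input and last if it is an output. The remaining tree has one input and one output fewer, and one factor is untouched. Induction gives (1).

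(2) The matrix entries of $H_{12}H_{23}H_{12}\in\cC_6$ are $\Tr\,R_{a_1}R_{a_2}R_{a_3b_3}R_{b_2}R_{b_1}$. Expand by (A4) and symmetrize in $a_1,a_2$. The alternating form disappears, and the two terms displayed in (A4) give a nonzero multiple of the required operator. The remaining terms are $((a_1a_2)(b_1b_2)|a_3b_3)$ and unions of caterpillars and factors $(\cdot|\omega)$. They belong to $\cC_6$ by the argument for (1).
\end{proof}

\section{Correlation functions and pencils of curves}

\subsection{Correlation functions}
Let $\Lambda$ be the Hodge line bundle, and let $\Omega_k\in V_k\ot V_k$ be dual to the normalized invariant form. Note that $\Omega_0=\1\ot\1$ and $\Omega_1=0$.

\begin{proposition}[\cite{CC,DGT,Gu}]\label{block}
On every curve of genus $g$, smooth or stable, with $n$ marked points and local coordinates, there is a linear map $F^V_g:V^{\ot n}\to\Lambda^{\ot12}$. It is holomorphic in families, $F_0^V(\1)=1$, and the following hold.
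\begin{enumerate}
\item Factors $\1$ may be inserted or deleted. Changes of coordinates act through the $L(k)$ with $k\ge0$. When two points carrying $a$ and $b$ collide, the Laurent coefficients are obtained by inserting the $a_{(k)}b$.
\item Suppose that a curve of genus $g$ is obtained from a possibly disconnected curve by sewing $r$ pairs of points with parameters $q_1,\dots,q_r$. Then
\[
F_g^V(t)=\theta\sum_{k_1,\dots,k_r}q_1^{k_1}\cdots q_r^{k_r}\,\widetilde F^V(t\ot\Omega_{k_1}\ot\cdots\ot\Omega_{k_r}).
\]
Here $\widetilde F^V$ is the product of the maps on the components, and $\theta$ is a nowhere vanishing holomorphic factor independent of $t$ and $V$.
\end{enumerate}
\end{proposition}

We indicate how this form of the statement follows from the references. The conformal blocks of $V$ form a line bundle \cite{DGT}, and $F_g^V$ is the block whose vacuum value is the section of $\Lambda^{\ot12}$ in \cite[Theorem 1.1]{CC}. The series in (2) converges to a block \cite{Gu}, so $\theta$ exists. Both blocks are horizontal for the Virasoro connection, up to scalar terms that depend only on the central charge. Hence $\theta$ depends on $V$ at most through a constant. Degenerating further to sewn spheres, where the trivialization in \cite[Theorem 1.1]{CC} is independent of $V$, shows that this constant is $1$.

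\begin{definition}
Let $t\in V_{h_1}\ot\cdots\ot V_{h_n}$ and $t^\natural\in V^\natural_{h_1}\ot\cdots\ot V^\natural_{h_n}$. The pair $(t,t^\natural)$ has \emph{weight} $\sum h_i$. It \emph{matches in genus $g$} if $F_g^V(t)=F_g^{V^\natural}(t^\natural)$ for all smooth pointed curves of genus $g$ and all local coordinates.
\end{definition}

The next lemma is immediate from Proposition \ref{block}.

\begin{lemma}\label{down}
Matching in genus $g$ is preserved by permutations, by $L(k)$ with $k\ge0$ on one factor, and by $a\ot b\mapsto a_{(k)}b$ on two factors. If a pair matches in genus $g\ge1$, then both the pair and its tensor product with $\Omega_2$ match in genus $g-1$.
\end{lemma}

\subsection{Pencils of curves}
For each $g$ in Table \ref{pencils}, a general curve of genus $g$ belongs to a very ample linear system $|C|$ of the indicated kind \cite{AS,MM,Mu}. For plane curves, the surface is the blow-up of $\PP^2$ at the nodes, which are in general position.

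None of these surfaces $S$ is embedded as a scroll or as the quadratic Veronese surface. So the singular members of a general pencil are irreducible with one node. Blowing up the base points gives a family over $\PP^1$. For this family, $\deg\Lambda=\chi(\mathcal O_S)+g-1$, and the number of singular fibres is $\delta=c_2(S)+C^2+4g-4$. Put $w_g=2\delta-12\deg\Lambda$.

\begin{table}[ht]
\caption{Pencils through a general curve}\label{pencils}
\begin{tabular}{|c|l|c|c|c|c|}\hline
$g$&$|C|$&$\dim|C|$&$\deg\Lambda$&$\delta$&$w_g$\\\hline
1&plane cubics&9&1&12&12\\
2&quartics with 1 node&11&2&20&16\\
3&plane quartics&14&3&27&18\\
4&type $(3,3)$ on $\PP^1\times\PP^1$&15&4&34&20\\
5&sextics with 5 nodes&12&5&40&20\\
6&sextics with 4 nodes&15&6&47&22\\
7&septics with 8 nodes&11&7&52&20\\
8, 9, 11&sections of a K3 surface&$g$&$g+1$&$6g+18$&24\\\hline
\end{tabular}
\end{table}

\begin{proposition}\label{up}
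Let $g$ be as in Table \ref{pencils}. Consider a pair with $n<\dim|C|$ factors and weight $w<w_g$. If it matches in genus $g-1$, then it matches in genus $g$.
\end{proposition}
\begin{proof}
We use induction on $w$. The images of the pair under the $L(k)$ with $k>0$ match in genus $g$. Therefore the difference $f=F^V_g(t)-F_g^{V^\natural}(t^\natural)$ transforms as a differential of order $h_i$ at the $i$-th point.

Since $n<\dim|C|$, a general $n$-pointed curve is a fibre of a general pencil, marked by $n$ of the base points. These give disjoint sections of self-intersection $-1$. So $f$ restricts to a section of a line bundle of degree $12\deg\Lambda+w<2\delta$ on $\PP^1$.

At a singular fibre, expand $f$ by Proposition \ref{block} (2). The constant term vanishes by assumption, and the linear term vanishes because $\Omega_1=0$. Thus $f$ has at least $2\delta$ zeros, and $f=0$.
\end{proof}

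\begin{theorem}\label{words}
Words in $\cC_{20}$ preserve matching in genus $5$, and words in $\cC_{23}$ preserve matching in genus $10$. The pair of scalars $(1,1)$ matches in genus $10$.
\end{theorem}
\begin{proof}
By Lemma \ref{down}, only the adjoint elementary operators need attention. Up to fixed constants, they are the insertion of $\Omega_2$, the maps $v\mapsto\sum_iu_i\ot(u_i)_{(h-1)}v$ on $U_h$, and the insertion of $\omega$. The vector $\omega$ is a fixed multiple of $m(\Omega_2)$: for $a\in Z_1$, the graded trace of $a_{(1)}$ is a cusp form of weight $2$, so $\Tr\,R_a=0$. Thus each of these operators inserts one $\Omega_2$ and then applies operations from Lemma \ref{down}.

Each of them also increases the number of factors. In $\cC_{23}$, its input therefore has at most $10$ factors and weight at most $23$. If the input matches in genus $10$, it matches in genus $11$ by Proposition \ref{up}. The output then matches in genus $10$ by Lemma \ref{down}. For $\cC_{20}$, use genus $6$ in the same way.

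The pair $(1,1)$ matches in genus $0$, hence in genus $9$ by Proposition \ref{up}. In genus $10$, the difference is a section of $\Lambda^{\ot12}$ vanishing to order at least two along the divisor of irreducible nodal curves. It is zero, because in genus $10$ the ratio of the weight of a nonzero section to this order is at least $7$ \cite{FP}.
\end{proof}

\subsection{Narrow tensors}
We call a tensor \emph{narrow} if it belongs to $\cC_{23}\cdot1$.

\begin{corollary}\label{transfer}
Evaluating the same words in $V^\natural$ and in $V$ defines a linear isometry between their spaces of narrow tensors. It commutes with the elementary operators on $\cT_{23}$.
\end{corollary}
\begin{proof}
For words $O$ and $O'$, the inner product $(O1|O'1)$ is the scalar component of $O^*O'1$. Its two values match in genus $10$, hence in genus $0$, so they are equal. In particular, if $O1$ vanishes for one VOA, then it has norm zero for the other, and so vanishes there too.
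\end{proof}

The composite of two operators that are narrow as tensors need not be narrow. In low degree we have the following substitute.

\begin{lemma}\label{powers}
Let $O$ be an operator on $\cP_4$ which, as a tensor, is given by a word in $\cC_{20}$ applied to $1$. Then $\Tr\,O^r$ is the same for $V$ and $V^\natural$ for every $r$.
\end{lemma}
\begin{proof}
By Proposition \ref{up}, a pair with at most eight factors of weight two that matches in genus $2$ also matches in genus $7$. By Theorem \ref{words}, the functional $(t,t^\natural)\mapsto(O|t)-(O^\natural|t^\natural)$ vanishes on such pairs. By linear algebra, each homogeneous block of $O$ is therefore a finite linear combination of the maps $F_2$ on pointed curves of genus $2$. The curves and coefficients are the same for $V$ and $V^\natural$.

Now take a pair in $B^{\ot j}\ot B^{\ot k}$, with $j,k\le4$, that matches in genus $7$. Apply the block $B^{\ot k}\to B^{\ot l}$ of $O$ to the second group of factors. To evaluate the result on a curve of genus $2$, sew that curve to each of the curves above at $l$ pairs of points. Then evaluate the original pair, divide by $\theta$, and take the coefficient of $q_1^2\cdots q_l^2$. For $l=0$, sew once and take the constant term. The sewn curves have genus at most $7$, so the result matches in genus $2$, hence in genus $7$. Starting with the identity of $\cP_4$, repeating this $r$ times and contracting proves the lemma.
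\end{proof}

\begin{lemma}\label{vanish}
Let $V=V^\natural$ and $t\in Z_k\ot B^{\ot l}$, where $l\le k\le5$ and $l\le4$. If $l=k$, assume that the full contraction of the two groups of factors is zero. Then $t$ is orthogonal to $\cC_{20}\cdot1$.
\end{lemma}
\begin{proof}
By Theorem \ref{words} applied to the pair $(0,t)$, it suffices to prove $F_g(t)=0$ for $g\le5$. We use induction on $l$, and then on $g$. We may assume $k\ge1$. Denote the marked points by $p_1,\dots,p_k,p_1',\dots,p'_l$.

By induction, contracting a factor of the second group with $\omega$, or with a factor of the first group, gives a tensor on which $F_g$ vanishes. Hence $F_g(t)$ is a quadratic differential in each point, with poles of order at most two at $p_i=p_j'$. By the definition of $Z_k$, it is symmetric in the $p_i$ and vanishes at $p_i=p_j$, necessarily to order at least two.

For $g=0$, it has at least $2(k-1)$ zeros and at most $2l$ poles in $p_1$. Since $2(k-1)-2l>-4$, it vanishes.

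For $g\ge1$, Proposition \ref{up} applies unless $g=1$ and $k\ge3$, or $g\in\{2,3\}$ and $k\ge4$. In these cases, use the plane model of degree $d=3$ or $4$, and choose a conic through $p_1,\dots,p_k$. It meets the curve in $2d-k\le4$ further points. Choose a pencil containing the curve and having these further points and the $p'_j$ among its base points. For general data, these are at most eight general points of the plane. So the pencil is general, and the conic is general among those through the $2d-k$ chosen base points.

The strict transform $\Gamma$ of the conic avoids the nodes of the fibres and the sections $p'_j$. It has degree $k$ over $\PP^1$, with $2k-2$ branch points. The relative canonical bundle has degree $-6+(2d-k)+2k$ on $\Gamma$. Let the $p_i$ run over the fibres of $\Gamma\to\PP^1$. Then $F_g(t)$ is divisible by the discriminant of this covering and, as in Proposition \ref{up}, by the square of each sewing parameter. The quotient is a section of a line bundle of degree
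\[
12\deg\Lambda+2l+2(2d+k-6)-(2k-2)-2\delta=2l+4d-10-w_g\le-2 .
\]
Hence $F_g(t)=0$.
\end{proof}

\section{Relations between two axes}
In this section $V=V^\natural$. We show that the relations of \cite{Sa,HRS} can be derived within $\cC_{2n}$.

Fix $n\ge5$, an axis $e$, and an orthogonal projection $\Pi$ on $\cT_{2n}$ that commutes with $\cC_{2n}$. For a polynomial $f(x,y)$ of degree at most $n$ in $y$, put
\[
\ell(f)=\big(f(e,\cdot)\,\big|\,\Pi E_n(e)\big).
\]
For $f,f'$ of degree at most $d$ in $y$, write $f\equiv_df'$ if $\ell((f-f')h)=0$ for every polynomial $h$ in $\lambda,\nu$ of degree at most $n-d$. Since $\Pi$ is symmetric and commutes with $\cC_{2n}$, we have two rules.
\begin{enumerate}
\item[(R1)] We may use any identity that holds for an axis $x$ and arbitrary $y$. We may also use $y^2=y$ and $(y|y)=1$ inside polynomials of degree at most $d$ in $y$.
\item[(R2)] If $f$ is the kernel of an element of $\cC_{2d}$, then $f(x,y)\equiv_df(y,x)$.
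\end{enumerate}

Set $a_0=x$ and $a_1=y$, and for $i\ge1$ set $a_{-i}=\tau_xa_i$ and $a_{1+i}=\tau_ya_{1-i}$. Then $a_i$ has degree $|i-1|$ in $x$ and degree $|i|$ in $y$. Exchanging $x$ and $y$ replaces $i$ by $1-i$. Put
\[
\sigma_{j,k}=a_ja_k-\beta(a_j+a_k),\quad \sigma=\sigma_{0,1},\quad\sigma'=\sigma_{-1,1},\quad\sigma''=\sigma_{0,2},\quad\lambda_k=(a_0|a_k).
\]

Rule (R2) applies to any tree with at most five leaves labelled by the $a_i$, and to $((xy)^2|a_ia_j)$, provided the degrees in $x$ and $y$ are at most $d$. Indeed, by \eqref{tau}, the tensor $\tau_y\in B\ot B$ is the image of $E_2(y)$ under an element of $\cC_4$, and likewise for $\tau_x$. The expression pairs a tensor product of copies of $x,\tau_x$ with a tensor product of copies of $y,\tau_y$. Each product has at most $d$ factors, and they are joined by the tree and by direct contractions. So Lemma \ref{tree} applies.

\begin{lemma}\label{euclid}
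The following hold, in the degree in $y$ of the left-hand side:
\[
(a_i|a_j)\equiv\lambda_{|i-j|},\qquad
(a_i|\sigma_{j,k})\equiv\beta\lambda_{|j-k|}+(1-2\beta)\lambda_{\gcd(i-j,\,j-k)}-\beta .
\]
\end{lemma}
\begin{proof}
By (R1), we may negate all indices. Together with (R2), this lets us translate $(i,j)$ until one index is zero, without raising the degree. This gives the first formula.

Next, consider $(a_i|a_ja_k)-\beta\big((a_i|a_j)+(a_j|a_k)+(a_i|a_k)\big)$. If one index is zero, we may also negate either of the others, because $x(a-\tau_xa)=\beta(a-\tau_xa)$. So, unless two indices are zero, we can make two of them positive. Then (R2) lowers $|i|+|j|+|k|$. These steps preserve $r=\gcd(i-j,j-k)$ and end at $(0,0,r)$, where the value is $(1-2\beta)\lambda_r-\beta$.
\end{proof}

Put $\zeta=(\xi^2+\eta)/14$, whose leading form is $\frac{32768}{49}(\lambda^2+8\nu)$. For polynomials in $\lambda,\nu$, we write $\sim$ for equality of leading forms.

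\begin{lemma}\label{vector}
By {\rm(R1)} in degree $2$, we have
\begin{align}
\sigma^2&=\sum_{|i|\le2}f_{|i|}a_i+c_1\sigma''+c_2\sigma'+f\sigma,\label{F1}\\
x\sigma'&=\sum_{|i|\le2}g_{|i|}a_i+c_3\sigma''+g\sigma.\label{F2}
\end{align}
Here the $c_i$ are constants, $f$ and $g$ have degree at most $1$ in $\lambda$, and $f_i,g_i$ are polynomials in $\lambda,\nu$ with
\begin{gather*}
f_2=\tfrac{49}{196608},\quad f_1\sim f_2\xi,\quad f_0\sim f_2\zeta,\quad c_1-c_2=-32f_2,\\
g_2=\tfrac7{6144},\quad g_1\sim\tfrac47g_2\xi,\quad g_0\sim-2g_2\zeta .
\end{gather*}
\end{lemma}
\begin{proof}
Let $w=(a_1+a_{-1})/2$, $w'=(a_2+a_{-2})/2$ and $\rho=\frac34\lambda+\beta\gamma-\beta$. From \eqref{tau} and (A1) we get
\begin{gather*}
xw=\sigma+\beta(x+w),\qquad xw'=\sigma''+\beta(x+w'),\qquad w^2=(\tfrac12+\beta)w+\tfrac12\sigma',\\
x\sigma=\gamma\sigma+\beta\gamma w+\rho x,\qquad w\sigma=\gamma\sigma+\tfrac12\beta\gamma(x+w')+\rho w .
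\end{gather*}
The vectors $v=\sigma+\beta w+(\beta-\lambda)x$ and $v'=\sigma-\gamma w+(\beta-\frac34\lambda)x$ satisfy
\[
xv=\alpha v,\quad xv'=0,\quad v-v'=\alpha(w-\lambda x),\quad \gamma(v|v)=\alpha\big(\nu-\beta\lambda-(1-\beta)\lambda^2\big).
\]
By (A1), $x(v'v')=0$, $x(vv')=\alpha vv'$ and $x(vv)=\alpha(v|v)x$. Therefore
\begin{gather*}
(\beta-\gamma)vv'=x\big((\gamma v+\beta v')(w-\lambda x)\big)-\gamma(v|v)x,\\
x\big((v+v')(w-\lambda x)\big)=(v|v)x .
\end{gather*}
Substituting the five products above turns the first equation into \eqref{F1}, with $c_1=-7/1536$ and $c_2=7/2048$. It turns the second into \eqref{F2}.
\end{proof}

Define
\begin{align*}
h_1&=\eta-\xi+(\xi-4)(\xi-13),\\
h_2&=4(\eta-\xi)+\xi^2+354\xi-1544,\\
h_3&=(\xi-256)(\xi-6)(\xi-11)+(\eta-\xi)(15\xi+66),\\
h_4&=616(\xi-4)(\xi-5)(\xi-13),
\end{align*}
and put $\Phi_4=h_1h_2-h_4$ and $\Phi_5=h_1h_3$. Both vanish at the nine points of Table \ref{nine}, and
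\begin{equation}\label{lead}
\Phi_4\sim(\xi^2+\eta)(\xi^2+4\eta),\qquad\Phi_5\sim(\xi^2+\eta)\,\xi\,(\xi^2+15\eta).
\end{equation}

\begin{proposition}\label{sakuma}
We have $\Phi_4\equiv_40$ and $\Phi_5\equiv_50$.
\end{proposition}
\begin{proof}
We use Lemma \ref{euclid} throughout. By (R1) and (R2), $(\sigma^2|a_1)\equiv_3(\sigma^2|x)$ and $(\sigma^2|a_2)\equiv_4(\sigma^2|x)$. By \eqref{F1}, $(\sigma^2|x)$ is congruent to a polynomial of degree at most $2$ in $\lambda,\nu$. Pairing \eqref{F1} with $a_1$ and with $a_2$ therefore expresses $\lambda_3$ and $\lambda_4$, in degrees $3$ and $4$, as polynomials in $\lambda,\nu$. Since $256\lambda_2=14\zeta-\xi^2$, we obtain
\[
256\lambda_3\sim\xi^3-15\xi\zeta,\qquad256\lambda_4\sim-\xi^4+16\xi^2\zeta-14\zeta^2 .
\]
Next, pair \eqref{tau} for $a=a_2$ with $a_2$, and pair \eqref{F2} with $a_2$. In degree $4$, this gives polynomials with
\begin{align*}
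(\sigma''|\sigma'')&\sim\tfrac34\lambda_2^2+\tfrac7{2048}\lambda_4\sim2^{-19}(-\xi^4-56\xi^2\zeta+1078\zeta^2),\\
(\sigma'|\sigma'')&\sim g_2\lambda_4+g_1\lambda_3+g_0\lambda_2\sim2^{-19}(-\xi^4+22\xi^2\zeta-98\zeta^2).
\end{align*}

By (R2), the three expressions $(\sigma^2|\sigma''-\sigma')$, $(\sigma|\sigma''-\sigma')$ and $(\sigma''|\sigma'')-(\sigma'|\sigma')$ are congruent to zero. Pairing \eqref{F1} with $\sigma''-\sigma'$ now gives
\[
\tfrac{15}{16}(\lambda_2-\lambda_1)(f_0-2f_1+2f_2)-32f_2(\sigma''-\sigma'|\sigma'')\equiv_40 .
\]
The leading form of this relation is that of $6\cdot2^{-14}f_2\,\zeta(3\xi^2-56\zeta)$.

Let $u$ be one of $\sigma^2,\sigma,\sigma',\sigma''$, and let $\bar u$ be obtained by exchanging $x$ and $y$. Then $\bar u$ is in the same list and is fixed by $\tau_x$. Hence
\[
(u|\sigma_{0,3})\equiv(\bar u|\sigma_{1,-2})\equiv(\bar u|\sigma_{-1,2})\equiv(u|\sigma_{-1,2}).
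\]
Pairing \eqref{F1} with $\sigma_{0,3}-\sigma_{-1,2}$ therefore gives
\[
(\lambda_3-\lambda_1)(f_0-f_1-f_2)\equiv_50 .
\]

Up to nonzero constants, these two relations have the leading forms \eqref{lead}. They also vanish at the nine points, because (R1) and (R2) hold for the functional $f\mapsto f(e,e')+f(e',e)$ for any axes $e,e'$.

It remains to see that a polynomial of degree at most $4$ vanishing at the nine points is a multiple of $\Phi_4$. Modulo $\Phi_4$, the four points with $\xi=\eta$ bring it to the form
\[
c(\xi-256)(\xi-13)(\xi-4)(\xi-6)+(\eta-\xi)h(\xi),\qquad\deg h\le2 .
\]
The columns $2B,4A,4B,6A$ then force $c=0$ and $h=0$.
\end{proof}

\section{Moments of the axes of $V^\natural$}
We keep $V=V^\natural$. Put $\mu_k=\sum_{e\in\cA}e^{\ot k}$, and let $M_n$ be the operator on $\cP_n$ with blocks $\mu_{k+l}$:
\[
M_np=\sum_{e\in\cA}p(e)E_n(e).
\]
Let $z_e$ be the orthogonal projection of $e^{\ot5}$ to $Z_5$.

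\begin{lemma}\label{moments}
\begin{enumerate}
\item There is $D_5\in\cC_{10}$, mapping $\cP_4$ into $\Sym^5B\cap Z_5^\perp$, such that $e^{\ot5}=z_e+D_5E_4(e)$ for all $e\in\cA$.
\item For $k\le9$, we have $\mu_k\in\cC_{20}\cdot1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The ideal generated by the leading forms \eqref{lead} contains every form of degree at least $5$ that is divisible by $\lambda^2+8\nu$.

(1) Take $n=5$ in Section 3, and let $\Pi$ be the projection onto the orthogonal complement of $\cC_{10}E_4(e)$. Then $\ell$ vanishes in degrees at most $4$, so Proposition \ref{sakuma} gives $\ell(\lambda^3(\lambda^2+8\nu))=0$. The tensor $\psi=\Pi e^{\ot5}$ is symmetric, and $m_{12}\psi=\Pi e^{\ot4}=0$. By \eqref{pi},
\[
|\pi_{12}\psi|^2=2\,\ell\big(\lambda^3(\lambda^2+8\nu)\big)=0 .
\]
Thus $e^{\ot5}\in Z_5+\cC_{10}E_4(e)$. The projection onto $Z_5$ belongs to $\cC_{10}$, so $D_5$ exists for this $e$. It works for all axes, since the Monster is transitive on $\cA$ and commutes with $\cC_{10}$.

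(2) Take $n=10$, and let $\Pi$ be the projection onto the Monster-invariant tensors orthogonal to $\cC_{20}\cdot1$. By (A3) and Lemma \ref{tree}, $\ell$ vanishes in degrees at most $5$. Proposition \ref{sakuma} also gives
\[
h_3h_4=h_2\Phi_5-h_3\Phi_4\equiv_70 .
\]
This polynomial has degree $6$, and its leading form is not divisible by $\lambda^2+8\nu$. So the leading forms of $\Phi_4$, $\Phi_5$ and $h_3h_4$ generate all forms of degree at least $6$. Up to degree $9$, we only need to multiply $h_3h_4$ by polynomials of degree at most $3=n-7$. By induction on the degree, $|\Pi e^{\ot k}|^2=\ell(\lambda^k)=0$ for $k\le9$. Since $\mu_k/N$ is the invariant component of $e^{\ot k}$, this proves (2).
\end{proof}

By Lemmas \ref{vanish} and \ref{moments} (2), there is a constant $\kappa\ge0$ such that
\begin{equation}\label{orth}
\sum_ez_e\ot E_4(e)=0,\qquad M_4\psi=\kappa\psi\quad(\psi\in Z_4).
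\end{equation}
Let $T$ be the span of the $z_e$, and let $P$ be the orthogonal projection onto $T$.

\begin{proposition}\label{P}
We have $P\in\cC_{12}$ and $\sum_ez_e\ot z_e=b^{-1}P$.
\end{proposition}
\begin{proof}
First we show that $b\kappa<4$. We may assume $\kappa>0$. By \eqref{orth}, restriction of polynomials to $\cA$ embeds $Z_4$ in the eigenspace of the matrix $(K(e,f))$ for the eigenvalue $b\kappa$. Moreover,
\[
\dim Z_4\ge\dim\Sym^4B-\dim V_4\cdot\dim\Sym^2B>4.5\cdot10^{19}.
\]
By \eqref{K2}, $(b\kappa)^2<4.2N/\dim Z_4<10$.

For $\psi\in Z_5$, let $v_e\in B$ be the contraction of $\psi$ with $e^{\ot4}$. Since $Z_5\subset B\ot Z_4$, Lemma \ref{moments} (1) and \eqref{orth} give
\[
\sum_e|v_e|^2=\kappa|\psi|^2,\qquad\sum_ev_e\ot e^{\ot5}=\kappa(1\ot D_5)\psi .
\]
Let $J\psi$ be the projection of $\sum_e(ev_e)\ot e^{\ot4}=\kappa\,m_{12}(1\ot D_5)\psi$ to $Z_5$, and let $J=0$ on $Z_5^\perp$. Then $J$ is symmetric, $J\in\cC_{12}$, and $(\psi|J\psi)=\sum_e(v_e|ev_e)$.

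If $\psi\perp T$, then $v_e\perp e$ for all $e$. By (A1), $(\psi|J\psi)\le\frac\kappa4|\psi|^2$.

Now let $\psi\in T$. Write $\psi=\sum_e\varphi(e)z_e$ with $\varphi(e)=(\psi_0|z_e)$ for some $\psi_0$. By \eqref{orth}, $\sum_e\varphi(e)E_4(e)=0$, so $\psi=\sum_e\varphi(e)\,e\ot E_4(e)$. Applying $1\ot K$ and pairing with $E_4(f)$ gives
\[
bv_f=\sum_e\varphi(e)K(e,f)e\qquad(f\in\cA).
\]
By \eqref{K}, $fv_f=b^{-1}\varphi(f)f$. Hence $J\psi=b^{-1}\psi$. Also $(\psi|z_f)=(fv_f|f)=b^{-1}\varphi(f)$, which proves the second assertion.

Since $b^{-1}>\kappa/4$, the space $T$ is a full eigenspace of $J$. Thus $P\in\cC_{12}$.
\end{proof}

Define $D:\cP_4\to\cP_5$ by $Dp=p+D_5p$, and write $M=M_5$. By \eqref{orth} and Proposition \ref{P},
\begin{equation}\label{M}
M=b^{-1}P+DM_4D^*,\qquad PD=0 .
\end{equation}
As a tensor, $P$ is obtained by applying an element of $\cC_{12}$ to one half of the identity of $B^{\ot5}$. This uses weight at most $22$. Hence $P$ and $M$ are narrow.

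\section{Construction of Ising vectors}
We return to an arbitrary $V$. Define $\mu_k$ for $k\le10$, and $M_4,M,D,P$, by evaluating in $V$ the words found in Section 4.

We will use Corollary \ref{transfer} in two ways. Linear identities among narrow tensors carry over from $V^\natural$ to $V$. So do inner products of narrow tensors, such as $\Tr(OM)$ and $\Tr(OMO'M)$ for words $O,O'$ in $\cC_{12}$.

In particular, \eqref{M} holds, and $P$ is an orthogonal projection with image in $Z_5$. The $\mu_k$ are symmetric, so they define a linear functional $\mathcal L$ on $\cP_{10}$ with $\mathcal L(pq)=(p|Mq)$ for $p,q\in\cP_5$. The relations $x^2=x$ and $(x|x)=1$ may be used under $\mathcal L$ within degree $10$.

\subsection{Multiplication operators}
By Lemma \ref{powers}, the symmetric operator $M_4$ has the same spectrum as in $V^\natural$. By \eqref{M}, $M$ is therefore positive semidefinite and has the same rank as in $V^\natural$.

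Let $Q=\cP_5/\ker M$, with the inner product $([p]|[q])=\mathcal L(pq)$. It is a Euclidean space of dimension at most $N$. Let $Q_4$ be the image of $\cP_4$. By \eqref{M},
\begin{equation}\label{split}
[p]=[D^*p]+[Pp]\in Q_4\oplus Q_4^\perp .
\end{equation}
An operator $O$ on $\cP_5$ induces an operator $\widehat O[p]=[OMp]$ on $Q$, which is symmetric if $O$ is. Let $K_i$ be the operator with kernel $(u_i|xy)K(x,y)$, and set
\[
A_i=\widehat K_i .
\]
For $V=V^\natural$, \eqref{K} shows that $Q$ is the space of functions on $\cA$ and that $A_i$ is multiplication by $x_i$.

\begin{lemma}\label{mult}
We have $\dim Q=N$, and the following hold for $p\in\cP_4$:
\begin{enumerate}
\item $A_i[p]=[x_ip]$ and $\sum_iA_i^2=1$;
\item $\sum_iA_i\widehat KA_i=1$ and $\sum_{i,j}u_iu_j\ot A_i\widehat KA_j=\sum_iu_i\ot A_i$;
\item $\sum_{i,j}[u_i,u_j]\ot A_i\widehat KA_j=0$;
\item $\sum_{i,j}u_iu_j\ot A_iA_j[p]=\sum_iu_i\ot A_i[p]$;
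\item $\sum_{i,j}[u_i,u_j]\ot A_iA_j[p]=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The symmetric operator $\widehat{\lambda K}$ and its square both have trace $N$, as in $V^\natural$. Since $\dim Q\le N$, the Cauchy--Schwarz inequality gives $\dim Q=N$ and $\widehat{\lambda K}=1$.

(1) Under $\mathcal L$, we may replace $\sum_ix_i(u_i|xy)=(x^2|y)$ by $\lambda$. Hence, for $q\in\cP_5$,
\begin{equation}\label{adj}
\sum_i(A_i[q]\,|\,[x_ip])=(\widehat{\lambda K}[q]\,|\,[p])=([q]|[p]).
\end{equation}
We have $\sum_iA_i^2=\widehat G$, where $G=\sum_iK_iMK_i$. The tensor $G$ is narrow, since it arises from $M$ by applying $K$ within each half and $H$ across the two halves. By \eqref{adj},
\[
\sum_i\big|A_i[p]-[x_ip]\big|^2=(\widehat G[p]\,|\,[p])-|[p]|^2 .
\]
Summing over an orthonormal basis of $Q_4$ gives $\Tr(GDM_4D^*)-\dim Q_4$. This number is zero in $V^\natural$, hence in $V$. Thus $A_i[p]=[x_ip]$, and \eqref{adj} gives $\widehat G=1$ on $Q_4$. The identity of narrow tensors $PGP=bP$ holds in $V^\natural$, hence in $V$. It gives $\widehat G=1$ on $Q_4^\perp$.

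(2) By (1), $A_i\widehat KA_j$ is induced by the kernel $x_iK(x,y)y_j$. Now use $\widehat{\lambda K}=1$ and the definition of $A_i$.

(3) By \eqref{br}, the squared norm of the left-hand side is
\[
(\mathcal L\ot\mathcal L)\Big(K^2\big((x^2|y^2)-\nu\big)\Big).
\]
This is an inner product of narrow tensors, and it vanishes in $V^\natural$ by \eqref{K}.

(4), (5) For $q\in\cP_4$, we have $([q]|A_iA_j[p])=\mathcal L(x_ix_jpq)$. This proves both identities for the components in $Q_4$. By \eqref{split}, it remains to prove
\begin{align*}
\sum_{i,j}u_iu_j\ot PK_iM(x_jp)&=\sum_iu_i\ot P(x_ip),\\
\sum_{i,j}[u_i,u_j]\ot PK_iM(x_jp)&=0 .
\end{align*}
Regard these linear maps of $p$ as tensors. To build the left-hand sides, start with $M$, of weight at most $20$. Applying $\sum_iu_i\ot K_i$ to the first half gives weight at most $22$. Combining the new factor with one factor of the second half gives weight at most $20$ for the product and $21$ for the bracket. Finally, applying $P\in\cC_{12}$ to the first half needs two more units of weight. So the tensors are narrow, and the identities carry over from $V^\natural$.
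\end{proof}

\subsection{Commutativity}

\begin{proposition}\label{comm}
The operators $A_i$ commute, and $\sum_{i,j}u_iu_j\ot A_iA_j=\sum_iu_i\ot A_i$.
\end{proposition}
\begin{proof}
Put
\[
\Delta_r=\sum_{i,j}(u_r|u_iu_j)A_iA_j-A_r .
\]
These operators are symmetric, and they vanish on $Q_4$ by Lemma \ref{mult} (4). For $p\in\cP_4$, let $S_p=\sum_{i,j}u_i\ot u_j\ot A_iA_j[p]$. For $Y\in\{1,K\}$ acting on $\cP_4$ and an operator $O$ on $B\ot B$, define
\[
\langle O\rangle_Y=\sum_p(S_p|OS_{Yp}),\qquad
\varepsilon_Y=\sum_p\sum_{j,l,r}(u_r|u_ju_l)\big(A_j[p]\,\big|\,\Delta_rA_l[Yp]\big).
\]
Here $p$ runs over an orthonormal basis of $\cP_4$ for the tensor inner product. Put $n_Y=\Tr(YM_4)$. Lemma \ref{mult} (1), (4) and (5), together with \eqref{br}, give
\begin{equation}\label{four}
\langle1\rangle_Y=\langle m^*m\rangle_Y=n_Y,\qquad\langle sH\rangle_Y=\langle H\rangle_Y=n_Y+\varepsilon_Y .
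\end{equation}

\emph{Step 1: $\varepsilon_K=\varepsilon_1=0$.} We have
\[
\langle O\rangle_K=\sum_{i,j,k,l}(u_i\ot u_j|O(u_k\ot u_l))\,\Tr(A_iA_kA_l\widehat KA_j).
\]
By \eqref{br}, the matrix entry of $m^*m-sH$ in this sum is $([u_l,u_j]\,|\,[u_k,u_i])$. So Lemma \ref{mult} (3) gives $\langle m^*m-sH\rangle_K=0$, and \eqref{four} gives $\varepsilon_K=0$.

If $p\perp Z_4$, then $P(x_jp)=0$, because $Z_5\subset B\ot Z_4$. In that case $A_j[p]\in Q_4$, and $p$ contributes nothing to $\varepsilon_Y$. Since $K=b$ on $Z_4$, it follows that $\varepsilon_K=b\varepsilon_1$. Thus $\varepsilon_1=0$.

\emph{Step 2: the $A_i$ commute on $Q_4$.} By \eqref{pi}, \eqref{four} and Step 1,
\begin{equation}\label{33}
\sum_p|\pi S_p|^2=33n_1+\langle s\rangle_1 .
\end{equation}
In $V^\natural$, Lemma \ref{moments} (1) and $\pi_{12}z_e=0$ give a word $W$ in $\cC_{12}$ with
\[
WE_5(e)=\pi(e\ot e)\ot E_4(e)\qquad(e\in\cA).
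\]
Evaluate $W$ in $V$. Pairing the second factor of $WE_5(x)$ with $p$ gives a polynomial in $x$ with values in $U_4$. Let $W_p\in U_4\ot Q$ be its class.

The sum $\sum_p|W_p|^2$ equals $\Tr(W^*WM)$. The sum $\sum_p(\pi S_p|W_p)$ is the inner product of the tensor $WM$ with the tensor of the map
\[
p\mapsto\sum_{i,j}\pi(u_i\ot u_j)\ot K_iM(x_jp).
\]
Both tensors are narrow, as they are built from $M$ within weight $22$. So the two sums have the same values as in $V^\natural$. There $W_p=\pi S_p$ and $|\pi(e\ot e)|^2=34$, so both sums equal $34n_1$. By \eqref{33},
\[
0\le\sum_p|\pi S_p-W_p|^2=\langle s\rangle_1-n_1=-\tfrac12\sum_p|S_p-sS_p|^2 .
\]
Hence $sS_p=S_p$ for all $p$.

\emph{Step 3: the $A_i$ commute on $Q$.} The operator $\widehat K$ is symmetric and has image in $Q_4$. By Step 2 and Lemma \ref{mult} (2),
\begin{align*}
\sum_iA_iA_rA_i&=\sum_{i,j,l}(u_r|u_ju_l)A_iA_j\widehat KA_lA_i\\
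&=\sum_{j,l}(u_r|u_ju_l)A_j\Big(\sum_iA_i\widehat KA_i\Big)A_l=A_r+\Delta_r .
\end{align*}
The same lemma gives $\sum_r\Tr(\Delta_rA_r)=\varepsilon_K=0$. Therefore, in the Hilbert--Schmidt norm,
\[
\sum_{i,r}|A_iA_r-A_rA_i|^2=2N-2\sum_r\Tr\big((A_r+\Delta_r)A_r\big)=0 .
\]
Finally, $A_r+\Delta_r=\sum_iA_iA_rA_i=A_r$, so $\Delta_r=0$.
\end{proof}

\subsection{Proof of the main theorem}
Choose an orthonormal basis $\varphi_1,\dots,\varphi_N$ of joint eigenvectors of the $A_i$. Define $e_k\in B$ by $A_i\varphi_k=(u_i|e_k)\varphi_k$. By Lemma \ref{mult} (1) and Proposition \ref{comm}, we have $(e_k|e_k)=1$ and $e_k^2=e_k$. So each $2e_k$ is an Ising vector.

By Lemma \ref{mult} (2), the matrix of $\widehat K$ in this basis satisfies
\[
\widehat K_{kl}\,e_ke_l=\delta_{kl}\,e_k .
\]
In particular, its diagonal entries are $1$. On the other hand, $\Tr\,\widehat K^2>N$ by \eqref{K2} and Corollary \ref{transfer}. Hence $\widehat K_{kl}\ne0$ for some $k\ne l$, and then $e_ke_l=0$. Thus $V$ contains two orthogonal Ising vectors, and $V\cong V^\natural$ by Theorem \ref{ALY}. This proves Theorem \ref{main}. Combining it with the classification and unitarity results for $V_1\ne0$ quoted in the Introduction gives Corollary \ref{71}. \qed

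\begin{remark}\label{rem}
Theorem \ref{words} does not use positivity. We use unitarity of $V$ to pass from vanishing norms to vanishing tensors in Corollary \ref{transfer}, in the inequalities and the diagonalization of Section 5, and to see that the resulting Virasoro VOAs are simple. By Theorem \ref{main}, the conjecture of Frenkel, Lepowsky and Meurman for strongly rational VOAs is now equivalent to the statement that every such holomorphic VOA of central charge $24$ with $V_1=0$ is unitary. We do not prove that statement.
\end{remark}

\begin{thebibliography}{CGGH}
\bibitem[ALY]{ALY} T. Abe, C.H. Lam and H. Yamada, A remark on $\mathbb Z_p$-orbifold constructions of the Moonshine vertex operator algebra, \emph{Math. Z.} 290 (2018), 683--697.
\bibitem[AS]{AS} E. Arbarello and E. Sernesi, The equation of a plane curve, \emph{Duke Math. J.} 46 (1979), 469--485.
\bibitem[CC]{CC} S. Carpi and G. Codogni, Vertex operator algebras, partition functions and Teichm\"uller modular forms, arXiv:2605.26972.
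\bibitem[CGGH]{CGGH} S. Carpi, T. Gaudio, L. Giorgetti and R. Hillier, Haploid algebras in $C^*$-tensor categories and the Schellekens list, \emph{Comm. Math. Phys.} 402 (2023).
\bibitem[Co]{Co} J.H. Conway, A simple construction for the Fischer--Griess monster group, \emph{Invent. Math.} 79 (1985), 513--540.
\bibitem[CF]{CF} R. Curto and L. Fialkow, Solution of the truncated complex moment problem for flat data, \emph{Mem. Amer. Math. Soc.} 119 (1996).
\bibitem[DGT]{DGT} C. Damiolini, A. Gibney and N. Tarasca, On factorization and vector bundles of conformal blocks from vertex algebras, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 57 (2024).
\bibitem[DGL]{DGL} C. Dong, R.L. Griess and C.H. Lam, Uniqueness results for the moonshine vertex operator algebra, \emph{Amer. J. Math.} 129 (2007), 583--609.
\bibitem[DL]{DL} C. Dong and X. Lin, Unitary vertex operator algebras, \emph{J. Algebra} 397 (2014), 252--277.
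\bibitem[EMS]{EMS} J. van Ekeren, S. M\"oller and N.R. Scheithauer, Construction and classification of holomorphic vertex operator algebras, \emph{J. Reine Angew. Math.} 759 (2020), 61--99.
\bibitem[FP]{FP} G. Farkas and M. Popa, Effective divisors on $\overline{\mathcal M}_g$, curves on K3 surfaces, and the slope conjecture, \emph{J. Algebraic Geom.} 14 (2005), 241--267.
\bibitem[FLM]{FLM} I. Frenkel, J. Lepowsky and A. Meurman, \emph{Vertex operator algebras and the Monster}, Academic Press, 1988.
\bibitem[GV]{GV} M.R. Gaberdiel and R. Volpato, Higher genus partition functions of meromorphic conformal field theories, \emph{J. High Energy Phys.} 06 (2009), 048.
\bibitem[Gu]{Gu} B. Gui, Convergence of sewing conformal blocks, arXiv:2011.07450.
\bibitem[HRS]{HRS} J.I. Hall, F. Rehren and S. Shpectorov, Universal axial algebras and a theorem of Sakuma, \emph{J. Algebra} 421 (2015), 394--424.
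\bibitem[La]{La} C.H. Lam, Unitary forms for holomorphic vertex operator algebras of central charge $24$, \emph{Lett. Math. Phys.} 113 (2023).
\bibitem[LS1]{LS1} C.H. Lam and H. Shimakura, Quadratic spaces and holomorphic framed vertex operator algebras of central charge 24, \emph{Proc. Lond. Math. Soc.} 104 (2012), 540--576.
\bibitem[LS2]{LS2} C.H. Lam and H. Shimakura, Classification of holomorphic framed vertex operator algebras of central charge 24, \emph{Amer. J. Math.} 137 (2015), 111--137.
\bibitem[LS3]{LS3} C.H. Lam and H. Shimakura, 71 holomorphic vertex operator algebras of central charge 24, \emph{Bull. Inst. Math. Acad. Sin. (N.S.)} 14 (2019).
\bibitem[LY]{LY} C.H. Lam and H. Yamauchi, A characterization of the moonshine vertex operator algebra by means of Virasoro frames, \emph{Int. Math. Res. Not.} (2007).
\bibitem[Ma]{Ma} A. Matsuo, Norton's trace formulae for the Griess algebra of a vertex operator algebra with larger symmetry, \emph{Comm. Math. Phys.} 224 (2001), 565--591.
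\bibitem[Mi]{Mi} M. Miyamoto, Griess algebras and conformal vectors in vertex operator algebras, \emph{J. Algebra} 179 (1996), 523--548.
\bibitem[MS]{MS} S. M\"oller and N.R. Scheithauer, A geometric classification of the holomorphic vertex operator algebras of central charge 24, \emph{Algebra Number Theory} 18 (2024).
\bibitem[MM]{MM} S. Mori and S. Mukai, The uniruledness of the moduli space of curves of genus 11, Lecture Notes in Math. 1016 (1983), 334--353.
\bibitem[Mu]{Mu} S. Mukai, Curves, K3 surfaces and Fano 3-folds of genus $\le10$, in \emph{Algebraic geometry and commutative algebra} I, Kinokuniya, 1988, 357--377.
\bibitem[No]{No} S.P. Norton, The Monster algebra: some new formulae, \emph{Contemp. Math.} 193 (1996), 297--306.
\bibitem[Sa]{Sa} S. Sakuma, 6-transposition property of $\tau$-involutions of vertex operator algebras, \emph{Int. Math. Res. Not.} (2007).
\bibitem[Sc]{Sc} A.N. Schellekens, Meromorphic $c=24$ conformal field theories, \emph{Comm. Math. Phys.} 153 (1993), 159--185.
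\end{thebibliography}

\end{document}
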